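\documentclass[a4paper,12pt]{amsart}
\usepackage[a4paper,left=28mm,right=28mm,top=32mm,bottom=32mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\DeclareMathOperator{\Capa}{cap}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\Ein}{\mathcal E_{\mathrm{in}}}
\newcommand{\Eout}{\mathcal E_{\mathrm{out}}}
\newcommand{\Gin}{\Gamma_{\mathrm{in}}}
\newcommand{\Gout}{\Gamma_{\mathrm{out}}}
\newcommand{\dH}{\,d\mathcal H^{N-1}}
\newcommand{\dm}{\,d\mathfrak m}
\newcommand{\dS}{\,d\mathfrak s}

\title[Isocapacitary stability with optimal constants]{The quantitative isocapacitary inequality with optimal dependence on the dimension and on $p$}
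\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the relative $p$-capacity deficit of a set in $\R^N$ is at least $c\,p(N-p)N^{-2}$ times the square of its Fraenkel asymmetry, where $c$ is an absolute constant. Up to the value of $c$, this is optimal for every $N$ and every $1<p<N$. On the way we obtain the quantitative isoperimetric inequality with a constant of the optimal order $1/N$. We also prove quadratic stability for all anisotropic $p$-capacities, crystalline ones included.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $N\ge2$ and $1<p<N$, and let $D^{1,p}(\R^N)$ be the completion of $C_c^\infty(\R^N)$ in the norm $\|\nabla u\|_{L^p}$. The \emph{$p$-capacity} of a measurable set $\Omega\subset\R^N$ is
\begin{equation}\label{e:cap}
\Capa_p(\Omega)=\inf\left\{\int_{\R^N}|\nabla u|^p\,dx:\ u\in D^{1,p}(\R^N),\ u\ge1\text{ a.e. on }\Omega\right\}.
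\end{equation}
The other customary definitions use fewer test functions, so our lower bounds apply to them too. All of them agree on bounded Lipschitz domains.

According to the \emph{isocapacitary inequality}, if $|\Omega|=|B_1|=\omega_N$, then
\[
\Capa_p(\Omega)\ge\Capa_p(B_1)=N\omega_N\left(\frac{N-p}{p-1}\right)^{p-1}.
\]
Its stability is usually measured by the following quantity.

\begin{defin}
The Fraenkel asymmetry of a set $\Omega$ with $0<|\Omega|<\infty$ is
\[
\A(\Omega)=\min\left\{\frac{|\Omega\Delta(z+rB_1)|}{|\Omega|}:\ z\in\R^N,\ r>0,\ |rB_1|=|\Omega|\right\}.
\]
\end{defin}

Lower bounds for the capacity in terms of $\A$ were first studied by Hall, Hayman, and Weitsman \cite{HHW}. Fusco, Maggi, and Pratelli \cite{FMP09} bounded the deficit from below by a multiple of $\A^{2+p}$. The sharp exponent was reached by De Philippis, Marini, and Mukoseeva \cite{DMM} for $p=2$, and by Mukoseeva in general.

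\begin{theorem}[\cite{Muk}]\label{t:muk}
There is $c(N,p)>0$ such that every open set $\Omega$ with $|\Omega|=|B_1|$ satisfies
\[
\Capa_p(\Omega)-\Capa_p(B_1)\ge c(N,p)\,\A(\Omega)^2.
\]
\end{theorem}

The proof goes by contradiction, through the selection principle of \cite{CL}, and gives no information on $c(N,p)$. Recently Guerra, Machado, and Ramos \cite{GMR} found a direct level set proof of the sharp quantitative Faber--Krahn inequality, with a computable constant. Their method was adapted to the fractional Faber--Krahn inequality in \cite{GNR} and to the fractional capacity in \cite{WL}. These results do not identify the size of the best constant.

To our knowledge, the size of the best constant was not known for the perimeter either, which corresponds to $p=1$. There the sharp exponent is due to \cite{FMP08}, and an explicit constant to Figalli, Maggi, and Pratelli, whose theorem covers all anisotropies. Let $K$ be a convex body with the origin in its interior, and let $h_K(\xi)=\max_{x\in K}x\cdot\xi$. Define $\A_K$ by replacing $B_1$ with $K$ in the definition of $\A$. For a set $E$ of finite perimeter with outer normal $\nu$, put $P_K(E)=\int_{\partial^*E}h_K(\nu)\dH$.

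\begin{theorem}[\cite{FiMP}]\label{t:fimp}
For every such $K$ and every set $E$ of finite perimeter with $0<|E|<\infty$,
\begin{equation}\label{e:wulff}
P_K(E)\ge N|K|^{\frac1N}|E|^{1-\frac1N}\left(1+\gamma\,\A_K(E)^2\right),
\end{equation}
where $\gamma=\gamma(N)>0$ is explicit and of order $N^{-17}$.
\end{theorem}

Better constants are known when $E$ is convex, see \cite{Har,KM}. For the Sobolev inequality, the optimal dimensional dependence of the stability constant was found by Dolbeault, Esteban, Figalli, Frank, and Loss \cite{DEFFL} for $p=2$, and by Zhou and Zou \cite{ZZ} for each fixed $p>1$, up to a factor depending on $p$.

\subsection{Main results and strategy of the proof}
We determine the best constant in Theorem \ref{t:muk} up to an absolute factor, simultaneously in $N$ and $p$.

\begin{theorem}\label{t:main}
There is an absolute constant $c>0$ such that for all $N\ge2$, all $1<p<N$ and all measurable $\Omega\subset\R^N$ with $|\Omega|=|B_1|$,
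\[
\frac{\Capa_p(\Omega)-\Capa_p(B_1)}{\Capa_p(B_1)}\ge c\,\frac{p(N-p)}{N^2}\,\A(\Omega)^2.
\]
For no pair $(N,p)$ does this hold with $c=34$, even among smooth bounded open sets.
\end{theorem}

The constant $c$ can be computed from the proof; we do not optimize it. Next, define the anisotropic capacity $\Capa_{p,K}$ by replacing $|\nabla u|$ with $h_K(-\nabla u)$ in \eqref{e:cap}. Theorem \ref{t:muk} extends to it with no assumption of smoothness, strict convexity or symmetry on $K$.

\begin{theorem}\label{t:mainK}
There is an absolute constant $c>0$ such that for all $1<p<N$, all convex bodies $K\subset\R^N$ with the origin in the interior and all measurable $\Omega$ with $|\Omega|=|K|$,
\[
\frac{\Capa_{p,K}(\Omega)-\Capa_{p,K}(K)}{\Capa_{p,K}(K)}\ge c\,\frac{p(N-p)}{N^4}\,\A_K(\Omega)^2.
\]
For $K=[-1,1]^N$ the inequality fails with the constant $3p(N-p)/N^3$.
\end{theorem}

Thus, in the class of all $K$, the exponent and the dependence on $p$ are optimal, while a gap of one power of $N$ remains open. Both theorems rest on an improvement of Theorem \ref{t:fimp}.

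\begin{theorem}\label{t:per}
There is an absolute constant $c>0$ such that \eqref{e:wulff} holds
\begin{itemize}
\item[(i)] with $\gamma=c/N$ if $K=B_1$;
\item[(ii)] with $\gamma=c/N^3$ for every $K$.
\end{itemize}
\end{theorem}

The order in (i) is optimal: two distant balls of equal size have asymmetry $1$ and relative deficit $2^{1/N}-1$. Part (ii), and hence Theorem \ref{t:mainK}, uses the recent solution of the Kannan--Lov\'asz--Simonovits conjecture (see \cite{BKL,BK}). With the earlier bound of \cite{Kla} one loses a factor $\log N$ in these two statements. Theorem \ref{t:main} uses neither result.

Section \ref{s:upper} contains the examples showing optimality. In Section \ref{s:local} we prove Theorem \ref{t:per}(i) for sets whose asymmetry is below an \emph{absolute} constant. As in \cite{FJ}, the deficit is the difference between the oscillation of the normal and a potential energy. Following an idea of \cite{DEFFL}, we treat moderate and large deviations from the ball separately. For the former we reach the spectral gap used by Fuglede \cite{Fug} by testing the normal against a bounded vector field, so the boundary need not be a graph. Similar dual fields appear in \cite{ZZ}; see also the calibrations of \cite{HL}. For the latter we collapse the unit ball to a point, by a map that decreases the oscillation of the normal, and apply the isoperimetric inequality to the small set that is left. In Section \ref{s:global} we remove the smallness assumption by a continuous deformation, in the manner of \cite{Chr,DEFFL}. As in \cite{ZZ}, the deformation is made of polarizations.

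Section \ref{s:wulff} proves Theorem \ref{t:per}(ii) along the mass transportation scheme of \cite{FiMP}. The new step is to carry the Poincar\'e inequality of $K$ over to $E$ by composing Brenier maps.

In Section \ref{s:transfer} we pass from the perimeter to the capacity. The idea of following the asymmetry along the level sets by a differential inequality comes from \cite{GMR}; see also \cite[Lemma 4.1]{WL}. We derive such an inequality by symmetrizing the maximum and the minimum of a test function and its rearrangement. This works for all $K$ and $p$ and loses only an absolute factor. Section \ref{s:proof} collects the results.

Throughout, $c$ and $C$ denote positive absolute constants that may change from line to line, and $\sigma$ is the uniform probability measure on $S^{N-1}$.

\section{Second order computations}\label{s:upper}

Put $a=\frac{N-p}{p-1}$, and let $\|\cdot\|_K$ be the gauge of $K$. The function $\min\{1,\|x\|_K^{-a}\}$ has energy $N|K|a^{p-1}$. This is the value of $\Capa_{p,K}(K)$; the lower bound is classical, and also follows from the proof in Section \ref{s:transfer}. We use the scale invariant deficit
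\[
\delta_{p,K}(\Omega)=\frac{\Capa_{p,K}(\Omega)}{N|K|a^{p-1}}\left(\frac{|K|}{|\Omega|}\right)^{1-\frac pN}-1.
\]

\begin{prop}\label{p:upper}
Let $1<p<N$. There are smooth bounded open sets with $\delta_{p,B_1}<34\,p(N-p)N^{-2}\A^2$. If $K=[-1,1]^N$, there are boxes with $\delta_{p,K}<3\,p(N-p)N^{-3}\A_K^2$. In both cases the asymmetry can be taken arbitrarily small.
\end{prop}

\begin{proof}
\textbf{The ball.} The spherical harmonic $Y=\sqrt{N(N+2)}\,\theta_1\theta_2$ satisfies
\[
\int Y\,d\sigma=0,\quad\int Y^2d\sigma=1,\quad\int|\nabla Y|^2d\sigma=2N,\quad\int|Y|\,d\sigma=\frac{2\sqrt{N(N+2)}}{\pi N}\ge\frac2\pi.
\]
For small $t>0$ let $\Omega_t=\{r\theta:0\le r<e^{tY(\theta)}\}$ and $f(s,\theta)=te^{-s}Y(\theta)$. Take the test function equal to $1$ on $\Omega_t$ and to $e^{-as}$ at the point $e^{s+f}\theta$, $s\ge0$. Since $\partial_sf=-f$, it gives
\begin{align*}
\frac{\Capa_p(\Omega_t)}{\Capa_p(B_1)}&\le\int_0^\infty ae^{-as}\int(1+|\nabla_\theta f|^2)^{\frac p2}(1-f)^{1-p}e^{(N-p)f}\,d\sigma\,ds\\
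&=1+\frac{a}{a+2}\left(pN+\frac{(N-1)^2+p-1}{2}\right)t^2+o(t^2).
\end{align*}
We have $\frac a{a+2}=\frac{N-p}{N+p-2}$ and $|\Omega_t|/\omega_N=1+\frac{N^2}2t^2+o(t^2)$. Hence
\[
\delta_{p,B_1}(\Omega_t)\le\frac{p(N-p)(N+1)}{2(N+p-2)}\,t^2+o(t^2)\le\frac32\,p(N-p)\,t^2+o(t^2).
\]
Let $B$ be the centered ball of volume $|\Omega_t|$. Since $\Omega_t=-\Omega_t$, for every $z$ we have $|B\Delta(B+z)|\le|(B-z)\Delta(B+z)|\le2|\Omega_t\Delta(B+z)|$. Therefore
\[
\A(\Omega_t)\ge\frac{|\Omega_t\Delta B|}{3|B|}\ge\frac{2N}{3\pi}\,t+o(t),
\]
and the claim follows from $27\pi^2/8<34$.

\medskip\noindent
\textbf{The cube.} Let $\epsilon_i=(-1)^i$ for $i\le2\lfloor N/2\rfloor$, and $\epsilon_N=0$ if $N$ is odd. Put $f_i(s)=te^{-s}\epsilon_i$. Let $\Omega_t$ be the centered box with half-sides $e^{t\epsilon_i}$, so that $|\Omega_t|=|K|$. The test function equal to $e^{-as}$ on the boundary of the box with half-sides $e^{s+f_i(s)}$ gives
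\[
\delta_{p,K}(\Omega_t)\le\int_0^\infty\frac{ae^{-as}}N\sum_ie^{-pf_i}(1-f_i)^{1-p}\,ds-1\le\frac{p(N-p)}{2(N+p-2)}\,t^2+o(t^2).
\]
It remains to note that $2(N+p-2)\ge N$ and $\A_K(\Omega_t)=2(1-e^{-t\lfloor N/2\rfloor})\ge\frac23Nt+o(t)$.
\end{proof}

\section{Stability of the perimeter for sets with small asymmetry}\label{s:local}

In this section $B=B_1$, $P$ is the Euclidean perimeter and $n=N-1$.

\begin{theorem}\label{t:local}
There are absolute constants $\varepsilon_0,c>0$ such that if $N\ge2000$, $|E|=|B|$ and $\A(E)<\varepsilon_0$, then
\[
n\,\frac{P(E)-P(B)}{P(B)}\ge c\,\A(E)^2.
\]
\end{theorem}

By approximation \cite[Chapter 13]{Mag} we may assume that $E$ is a bounded open set with polyhedral boundary.

\subsection{Splitting the deficit}
Write $x=r\theta$ with $\theta\in S^{N-1}$, and set
\[
s=r^n,\qquad\lambda=\frac{P(B)}n,\qquad\text{so that}\qquad dx=\lambda\,r\,ds\,d\sigma.
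\]
Let $E_\theta=\{s>0:s^{1/n}\theta\in E\}$. For a.e. $\theta$ the ray meets $\partial E$ transversally at finitely many points. Write $\nu_r=\nu\cdot\theta$ and $\nu_\tau=\nu-\nu_r\theta$. By the area formula, for Borel $F\ge0$,
\begin{equation}\label{e:area}
\frac1\lambda\int_{\partial E}F\,|\nu_r|\dH=n\int\sum_{0<s\in\partial E_\theta}s\,F(s^{1/n}\theta)\,d\sigma.
\end{equation}
Define
\[
\E(E)=\frac1\lambda\int_{\partial E}(1-\nu_r)\dH=\frac1\lambda\left(P(E)-\int_E\frac nr\,dx\right)
\]
and $L(s)=n(s^{1/n}-1)=n(r-1)$. Note that
\begin{equation}\label{e:L}
\max\{-n,\log s\}\le L(s)\le2(\sqrt s-1).
\end{equation}
Since $\E(B)=0$ and $|E|=|B|$, we have
\begin{equation}\label{e:split}
n\,\frac{P(E)-P(B)}{P(B)}=\E(E)-\Gamma,\qquad\Gamma:=\iint(1_E-1_B)\,L\,ds\,d\sigma.
\end{equation}
The integrand in $\Gamma$ is nonnegative. We write $\E(E)=\Ein+\Eout$ and $\Gamma=\Gin+\Gout$ for the contributions of $\{s<4\}$ and $\{s>4\}$, and put
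\[
M=\frac{|E\cap\{s>4\}|}\lambda,\qquad\Theta=\Gin+M.
\]
The following function replaces the parametrization of a nearly spherical set:
\[
g(\theta)=\int_0^4\left(1_{E_\theta}-1_{(0,1)}\right)\chi\,ds\in\left[-\tfrac32,2\right],\qquad\chi(s)=\min\{2,s^{-1/2}\}.
\]

\subsection{Choice of the center}

\begin{lemma}\label{l:center}
After a translation of $E$ we have $\int g(\theta)\,\theta\,d\sigma=0$ and
\[
|E\Delta B|\le C\omega_N\A(E)^{1/4},\qquad c\,\A(E)^2\le\Theta\le C\A(E)^{1/8}.
\]
\end{lemma}

\begin{proof}
Let $W(s)=\int_1^{\min\{s,4\}}\chi(t)\,\frac{dt}t$, seen also as a radial function on $\R^N$. Let $\omega$ be either $|W|$, or the function equal to $|L|/r$ for $s<4$ and to $1$ for $s\ge4$. In both cases, by \eqref{e:L} and $\min\{\sqrt s,1\}\le r\le2$ on $\{s<4\}$,
\[
\omega\ge c\min\{|s-1|,1\},\qquad\int_0^4\omega^2r\,ds\le C,\qquad\omega\le C\ \text{ for }s\ge4.
\]
Consequently, if $|F|=|B|$ and $d=|F\Delta B|/\lambda\le2$, then
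\begin{equation}\label{e:weights}
c\,d^2\le\frac1\lambda\int_{F\Delta B}\omega\,dx\le C\sqrt d.
\end{equation}
The upper bound is the Cauchy--Schwarz inequality. The lower bound holds because the shell $\{|s-1|<d/8\}$ has measure at most $\lambda d/2$.

Consider
\[
J(z)=\int_{(E-z)\Delta B}|W|\,dx=\int_EW(x-z)\,dx-\int_BW\,dx.
\]
The function $W-W(4)$ is nonpositive, compactly supported and in $W^{1,1}(\R^N)$. Hence $J$ is $C^1$ and attains its minimum. We translate $E$ so that this happens at $z=0$. As $\nabla W=n\chi\,1_{\{s<4\}}\,\theta/r$, the equation $\nabla J(0)=0$ says that $\int g\,\theta\,d\sigma=0$.

Now compare $J(0)$ with the value of $J$ at an optimal center for $\A(E)$. Since $\omega_N\le\lambda\le2\omega_N$, \eqref{e:weights} gives $(|E\Delta B|/\lambda)^2\le C\A(E)^{1/2}$. The bounds on $\Theta$ follow from \eqref{e:weights} with $F=E$ and the second choice of $\omega$.
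\end{proof}

From now on $E$ is translated in this way.

\subsection{The inner region}

\begin{lemma}\label{l:inner}
If $N\ge2000$, then $\Gin\le\frac78\Ein+4\Theta^2$.
\end{lemma}

\begin{proof}
Let $\Sigma=\partial E\cap\{s<4\}$. We have $\Ein=\mathcal T+\mathcal R$, where
\[
\mathcal T=\frac1{2\lambda}\int_\Sigma|\nu_\tau|^2\dH,\qquad\mathcal R=\frac1{2\lambda}\int_\Sigma(1-\nu_r)^2\dH.
\]
Set $\bar g=\int g\,d\sigma$ and $V=\int(g-\bar g)^2d\sigma$.

\medskip\noindent
\textbf{Step 1: the variance of $g$.} Let $(H_t)$ be the heat semigroup on $S^{N-1}$ and let $\varphi=-\int_0^\infty H_t(g-\bar g)\,dt$. Then $\Delta\varphi=g-\bar g$ and $\varphi\in C^1\cap W^{2,2}$. By Lemma \ref{l:center}, $g-\bar g$ is orthogonal to the spherical harmonics of degrees $0$ and $1$, and the next eigenvalue of $-\Delta$ is $2N$. Moreover, the sphere has Ricci curvature $\kappa=N-2$, so $|\nabla H_tg|^2\le\kappa(e^{2\kappa t}-1)^{-1}\|g\|_\infty^2$ by \cite[Theorem 4.7.2]{BGL}. Since $\int_0^\infty(e^{2t}-1)^{-1/2}dt=\pi/2$ and $|g|\le2$, we obtain
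\begin{equation}\label{e:phi}
\int|\nabla\varphi|^2d\sigma\le\frac V{2N},\qquad\|\nabla\varphi\|_\infty^2\le\frac{\pi^2}{N-2}.
\end{equation}

The field $1_{\{s<4\}}\chi(s)\nabla\varphi(\theta)$ is tangent to the spheres centered at the origin, and its divergence is $1_{\{s<4\}}\chi\,\Delta\varphi/r$. Therefore
\[
V=\int g\,\Delta\varphi\,d\sigma=\frac1\lambda\int_\Sigma\chi\,\nabla\varphi\cdot\nu_\tau\dH.
\]
(To justify this, approximate $\varphi$ by smooth functions in $C^1\cap W^{2,2}$, and $\chi$ boundedly and pointwise by functions in $C_c^\infty(0,4)$.) By Young's inequality,
\begin{equation}\label{e:young}
2V\le\mathcal T+\frac2\lambda\int_\Sigma\chi^2|\nabla\varphi|^2\,\nu_r\dH+\frac2\lambda\int_\Sigma\chi^2|\nabla\varphi|^2(1-\nu_r)\dH.
\end{equation}
Along a ray the signs of $\nu_r$ alternate, while $s\chi^2=\min\{4s,1\}$ is nondecreasing with values in $[0,1]$. So the signed sum of $s\chi^2$ over the points of $\Sigma$ on the ray is at most $1$. By \eqref{e:area} and \eqref{e:phi}, the second term on the right of \eqref{e:young} is at most $2n\int|\nabla\varphi|^2d\sigma\le V$. The third is at most $\frac{8\pi^2}{N-2}\Ein$. Thus
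\begin{equation}\label{e:V}
V\le\mathcal T+\tfrac1{20}\Ein.
\end{equation}

\medskip\noindent
\textbf{Step 2: an estimate on each ray.} Let $G(b)=\int_1^b\chi\,ds$. We claim that
\begin{equation}\label{e:G}
\int_1^bL\,ds\le\tfrac56\,G(b)^2\qquad\text{for }0\le b\le4.
\end{equation}
Put $w=\sqrt b$. Then $G(b)=2(w-1)$ for $b\ge\frac14$ and $G(b)=2b-\frac32$ for $b\le\frac14$. By \eqref{e:L}, the integral in \eqref{e:G} is at most
\begin{align*}
4\int_1^wt(t-1)\,dt&\le\tfrac{10}3(w-1)^2&&\text{if }1\le b\le4,\\
4\int_w^1t\log\tfrac1t\,dt&\le2(1-w)^2&&\text{if }\tfrac14\le b\le1,\\
1-b+b\log b&\le1-2b\le\tfrac12\left(\tfrac32-2b\right)^2&&\text{if }0\le b\le\tfrac14,
\end{align*}
which proves the claim.

Let $(s_*,b)=(s_*(\theta),b(\theta))$ be the last component of $E_\theta\cap(0,4)$, with $s_*=b=0$ if this set is empty. Then $E_\theta\cap(0,4)$ is obtained from $(0,b)$ by removing a subset of $(0,s_*]$. Hence $|G(b)-g|\le2s_*$, and so $G(b)^2\le g^2+8s_*$. Using $L\ge-n$ and \eqref{e:G}, we get
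\[
\int_0^4\left(1_{E_\theta}-1_{(0,1)}\right)L\,ds\le\int_1^bL\,ds+ns_*\le\tfrac56g^2+(n+7)s_*\le\tfrac56\left(g^2+2ns_*\right).
\]
If $s_*>0$, the ray enters $E$ at $s_*$. There $\nu_r<0$, so $\frac12(1-\nu_r)^2\ge2|\nu_r|$. By \eqref{e:area}, $2n\int s_*\,d\sigma\le\mathcal R$. Integrating in $\theta$ and using \eqref{e:V}, we find
\[
\Gin\le\tfrac56\left(V+\mathcal R\right)+\bar g^2\le\tfrac78\Ein+\bar g^2.
\]

\medskip\noindent
\textbf{Step 3: the mean of $g$.} The constraint $|E|=|B|$ gives
\[
\bar g=\iint_{\{s<4\}}(1_E-1_B)(\chi-r)\,ds\,d\sigma-M.
\]
We have $|r-1|=|L|/n$, and $|\chi-1|\le|L|$ by \eqref{e:L}. Thus $|\bar g|\le2\Gin+M\le2\Theta$.
\end{proof}

\subsection{The outer region}

\begin{lemma}\label{l:outer}
If $|E\setminus B|\le e^{-64}\omega_N$, then $\Gout+M\le\Eout+\frac1{16}\Ein$.
\end{lemma}

\begin{proof}
We may assume $|E\setminus B|>0$. For $r>1$ set
\[
w=r^{n/2},\qquad\psi(w)=\max\left\{\frac{w-1}4,\ w-\frac74\right\},\qquad k=\frac{\psi(w)}w.
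\]
Then $\psi'=\frac14$ for $1<s<4$, $\psi'=1$ for $s>4$, and $0<k\le\psi'\le1$. Define
\[
\Phi(r\theta)=\psi(w)^{2/n}\theta=k^{2/n}r\theta,\qquad F=\Phi(E\setminus\overline B).
\]
The map $\Phi$ is a locally bi-Lipschitz bijection from $\R^N\setminus\overline B$ to $\R^N\setminus\{0\}$. It stretches tangential directions by $k^{2/n}$ and the radial one by $k^{2/n}\psi'/k$. So its Jacobian is $k^{1+2/n}\psi'\le1$, and its cofactor matrix sends $\nu$ to $k^2\nu_r\theta+k\psi'\nu_\tau$. The origin carries no perimeter, as one sees by removing from $F$ balls of vanishing radius. Hence, with $\alpha=(k/\psi')^2\in[0,1]$,
\[
\E(F)=\frac1\lambda\int_{\partial E\setminus\overline B}(\psi')^2\left(\sqrt{\alpha^2\nu_r^2+\alpha(1-\nu_r^2)}-\alpha\nu_r\right)\dH.
\]
The bracket is at most $1-\nu_r$, because
\[
\bigl(1-(1-\alpha)\nu_r\bigr)^2-\alpha^2\nu_r^2-\alpha(1-\nu_r^2)=(1-\alpha)(1-\nu_r)^2\ge0.
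\]
Thus $\E(F)\le\Eout+\frac1{16}\Ein$, and it remains to bound $\E(F)$ from below.

Write $|F|=\omega_N\rho^N$. Since $|F|\le|E\setminus B|$, we have $n\log\frac1\rho\ge32$. The isoperimetric inequality $P(F)\ge N|F|/\rho$ gives
\[
\lambda\,\E(F)\ge\omega_N\rho^n+n\int_F\left(\frac1\rho-\frac1{|y|}\right)dy\ge n\int_F\left(\frac1\rho-\frac1{|y|}\right)_+dy,
\]
where we used $n\int_{B_\rho}(|y|^{-1}-\rho^{-1})\,dy=\omega_N\rho^n$. We keep only the image of $E\cap\{s>4\}$ and change variables:
\[
\E(F)\ge\iint_{E\cap\{s>4\}}nk\left(\frac{k^{2/n}r}\rho-1\right)ds\,d\sigma.
\]
For $s>4$ we have $k\ge\frac18$, $1-k\le\frac2w$ and $1-\frac1r\le\frac2n\log w$. Using also $t-1\ge\log t$, we get
\begin{align*}
\frac1r\left[nk\left(\frac{k^{2/n}r}\rho-1\right)-L\right]&=nk\left(\frac{k^{2/n}}\rho-1\right)-n(1-k)\left(1-\frac1r\right)\\
&\ge kn\log\frac1\rho-2k\log\frac1k-\frac{4\log w}w\ge4-\frac6e\ge1.
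\end{align*}
Hence $\E(F)\ge\iint_{E\cap\{s>4\}}(L+r)\,ds\,d\sigma=\Gout+M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
By Lemma \ref{l:center} we can fix an absolute $\varepsilon_0$ so small that Lemma \ref{l:outer} applies and $\Theta\le\frac1{140}$. Lemmas \ref{l:outer} and \ref{l:inner} then give
\[
\E(E)-\Gamma\ge\tfrac{15}{16}\Ein-\Gin+M\ge\tfrac{15}{14}\left(\Gin-4\Theta^2\right)-\Gin+M\ge\frac\Theta{14}-5\Theta^2\ge\frac\Theta{28}.
\]
We conclude by \eqref{e:split} and $\Theta\ge c\A(E)^2$.
\end{proof}

\section{Reduction to sets with small asymmetry}\label{s:global}

Let $H$ be a half-space and let $E'$ be the reflection of $E$ in $\partial H$. The polarization of $E$ is
\[
E^H=\bigl((E\cup E')\cap H\bigr)\cup\bigl((E\cap E')\setminus H\bigr).
\]
We recall that $|E^H|=|E|$ and $P(E^H)\le P(E)$, and that a suitable sequence of iterated polarizations of $E$ converges in $L^1$ to a ball, see \cite{BS,VS}.

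\begin{proof}[Proof of Theorem \ref{t:per}\textup{(i)}]
For $N<2000$ we use Theorem \ref{t:fimp}. Let $N\ge2000$. By scaling and approximation we may assume that $E$ is bounded and $|E|=|B_1|$. By Theorem \ref{t:local} we may assume that $\A(E)\ge\varepsilon_0$.

Let $E_0=E,E_1,\dots$ be iterated polarizations converging to a ball. Let $j$ be the first index with $\A(E_j)<\varepsilon_0/2$, and write $E_j=E_{j-1}^H$. Translate $H$ until it contains the bounded set $E_{j-1}$. The corresponding polarizations of $E_{j-1}$ move continuously in $L^1$ from $E_j$ to $E_{j-1}$. So one of them, say $F$, has $\A(F)=\varepsilon_0/2$. Since $P(F)\le P(E)$ and $\A(E)\le2$, Theorem \ref{t:local} applied to $F$ gives
\[
N\,\frac{P(E)-P(B_1)}{P(B_1)}\ge\frac{c\,\varepsilon_0^2}4\ge\frac{c\,\varepsilon_0^2}{16}\,\A(E)^2.\qedhere
\]
\end{proof}

\section{Stability of the anisotropic perimeter}\label{s:wulff}

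Here we prove Theorem \ref{t:per}(ii). Inequality \eqref{e:wulff} does not change if we translate $K$, or apply the same invertible linear map to $K$ and $E$. It also passes to limits in $K$. So we may assume that $K$ is smooth and uniformly convex, and that the uniform probability measure $\mathfrak m_K$ on $K$ has mean zero and identity covariance. We use three known facts.

\begin{itemize}
\item[(a)] $B_1\subset K\subset B_{N+1}$, by \cite[Theorem 4.1]{KLS}.
\item[(b)] $\Var_{\mathfrak m_K}\phi\le C_P\int|\nabla\phi|^2\,d\mathfrak m_K$ for smooth $\phi$, with an absolute constant $C_P\ge1$ \cite{BKL,BK}. (The bound of \cite{Kla} is $C_P\le C\log N$.)
\item[(c)] Take two probability densities that are smooth and positive on the closures of two smooth, bounded, uniformly convex domains. The Brenier map between them is a smooth diffeomorphism of the closures, and its gradient is symmetric and positive definite \cite{Caf,Urb}.
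\end{itemize}

In order to use (c) we work with smooth densities instead of sets. Let $f$ be smooth and positive on a closed ball $U$ and zero outside it, with $\int f=|K|$. Put $\mathfrak m=f\,dx/|K|$. Write the distributional gradient of $f$ as $-|K|\,\nu\,\mathfrak s$, where $\mathfrak s$ is a positive measure and $|\nu|=1$. Thus
\begin{equation}\label{e:gg}
\int\Div Z\dm=\int Z\cdot\nu\dS
\end{equation}
for every Lipschitz field $Z$ on $U$. Define
\[
D=\int h_K(\nu)\dS-N-\int\log f\dm.
\]

\begin{lemma}\label{l:wulff}
We have $D\ge0$, and there is $z\in\R^N$ with $\mathfrak m\bigl(\R^N\setminus(z+K)\bigr)\le CN\sqrt{C_PD}$.
\end{lemma}

\begin{proof}
\textbf{Step 1: the Brenier map.} Let $T:U\to K$ be the Brenier map from $\mathfrak m$ to $\mathfrak m_K$, so that $\det\nabla T=f$. Let $\lambda_i>0$ be the eigenvalues of $\nabla T$ and let $Q=\sum_i(\lambda_i-1-\log\lambda_i)$. Then $\Div T=N+\log f+Q$, and \eqref{e:gg} gives
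\begin{equation}\label{e:D}
D=\int Q\dm+\int\bigl(h_K(\nu)-T\cdot\nu\bigr)\dS.
\end{equation}
Both integrands are nonnegative, so $D\ge0$. We may assume $D\le1$. Let $X(x)=x-T(x)$. Since $t-1-\log t\ge\frac14\min\{|t-1|^2,|t-1|\}$, the Hilbert--Schmidt norm of $\nabla X$ satisfies
\begin{equation}\label{e:DX}
|\nabla X|\le2\sqrt Q+4Q,\qquad\text{and so}\qquad\int|\nabla X|\dm\le6\sqrt D.
\end{equation}

\medskip\noindent
\textbf{Step 2: a Poincar\'e inequality for $\mathfrak m$.} Let $\phi$ be smooth on $U$, with $|\phi|\le1$ and $|\nabla\phi|\le g_1+g_2$, where $g_1,g_2\ge0$. We claim that
\begin{equation}\label{e:poinc}
\Var_{\mathfrak m}\phi\le C\left(C_P\int g_1^2\dm+N\int g_2\dm+D\right).
\end{equation}
After subtracting the mean and dividing by $4$, we may assume that $\int\phi\dm=0$ and $|\phi|\le\frac12$. Put $\tilde\phi=\phi\circ T^{-1}$, and let $R_\pm:K\to K$ be the Brenier map from $(1\pm\tilde\phi)\mathfrak m_K$ to $\mathfrak m_K$.

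Let $w$ solve $\Delta w=\tilde\phi$ in $K$ with zero Neumann data. By (b), $\int|\nabla w|^2d\mathfrak m_K\le C_P\int\phi^2\dm$. The densities $\varrho_t=1\pm(1-t)\tilde\phi\ge\frac12$, $0\le t\le1$, are transported by the velocity field $\pm\nabla w/\varrho_t$. Its flow has quadratic cost at most $2\int|\nabla w|^2d\mathfrak m_K$. By the optimality of $R_\pm$ and $\varrho_0\ge\frac12$,
\begin{equation}\label{e:R}
\int|R_\pm(y)-y|^2\,d\mathfrak m_K(y)\le4C_P\int\phi^2\dm.
\end{equation}

A product of two symmetric positive definite matrices has positive eigenvalues. Hence
\[
\Div(R_\pm\circ T)\ge N+\log\det\nabla(R_\pm\circ T)=N+\log f+\log(1\pm\phi).
\]
The field $Z=\sum_\pm\frac{1\pm\phi}2\,R_\pm\circ T$ takes values in $K$, so $Z\cdot\nu\le h_K(\nu)$. Since $\sum_\pm(1\pm\phi)\log(1\pm\phi)\ge\phi^2$, \eqref{e:gg} yields
\[
2D\ge\int\phi^2\dm+\int\nabla\phi\cdot(R_+-R_-)\circ T\dm.
\]
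By \eqref{e:R} and (a), with norms taken in $L^2(\mathfrak m)$,
\[
\|\phi\|^2\le2D+4\sqrt{C_P}\,\|g_1\|\,\|\phi\|+2(N+1)\int g_2\dm,
\]
and \eqref{e:poinc} follows.

\medskip\noindent
\textbf{Step 3: $X$ is almost constant.} For $\xi\in\R^N$ apply \eqref{e:poinc} to $\cos(N\xi\cdot X)$ and $\sin(N\xi\cdot X)$, with
\[
g_1=N|\nabla X\,\xi|\,1_{\{Q\le1\}},\qquad g_2=N|\nabla X\,\xi|\,1_{\{Q>1\}}.
\]
The two variances add up to $1-|\int e^{iN\xi\cdot X}\dm|^2$. Averaging over a standard Gaussian $\xi$ and using \eqref{e:D} and \eqref{e:DX}, we get
\[
\iint\left(1-e^{-N^2|X(x)-X(x')|^2/2}\right)d\mathfrak m(x)\,d\mathfrak m(x')\le CC_PN^2D.
\]
So for some $z=X(x')$ the function $\zeta=\min\{N|X-z|,1\}$ satisfies
\begin{equation}\label{e:zeta}
\int\zeta\dm\le\left(\int\zeta^2\dm\right)^{1/2}\le CN\sqrt{C_PD}.
\end{equation}
Translating $f$, we may assume $z=0$.

\medskip\noindent
\textbf{Step 4: the mass outside $K$.} By (a), $\|x\|_K\le\|T(x)\|_K+\|X(x)\|_K\le1+|X(x)|$. Thus
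\[
\eta(x):=\min\{N(\|x\|_K-1)_+,1\}\le\zeta(x).
\]
The field $Z=\eta\,x/\|x\|_K$ satisfies $Z\cdot\nu\le\zeta\,h_K(\nu)$ and $\Div Z\ge N\,1_{\{0<\eta<1\}}$. Therefore
\[
\mathfrak m(\R^N\setminus K)=\mathfrak m(\{\eta>0\})\le\int\zeta\dm+\frac1N\int\zeta\,h_K(\nu)\dS.
\]
By \eqref{e:D}, \eqref{e:gg} and (a),
\[
\int\zeta\,h_K(\nu)\dS\le D+\int\Div(\zeta T)\dm\le D+N\int\zeta\dm+\left(\sqrt N+N(N+1)\right)\int|\nabla X|\dm.
\]
We conclude by \eqref{e:DX} and \eqref{e:zeta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:per}\textup{(ii)}]
We may assume that $|E|=|K|$ and that $E$ is compactly contained in the interior of a closed ball $U$. Let $(\varrho_j)$ be mollifiers and let $f_j=c_j(1_E*\varrho_j+\frac1j)1_U$, with $c_j\to1$ chosen so that $\int f_j=|K|$. Then $f_j\to1_E$ in $L^1$ and $\int f_j\log f_j\to0$. As $h_K$ is sublinear, the corresponding quantities $D_j$ satisfy $\limsup D_j\le P_K(E)/|K|-N$. Lemma \ref{l:wulff} gives
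\[
\A_K(E)^2=4\min_z\frac{|E\setminus(z+K)|^2}{|K|^2}\le CC_PN^3\left(\frac{P_K(E)}{N|K|}-1\right).\qedhere
\]
\end{proof}

\section{Reduction of the capacity to the perimeter}\label{s:transfer}

\begin{theorem}\label{t:transfer}
Suppose that, for a given $K$, \eqref{e:wulff} holds for all $E$ with some $0<\gamma\le1/N$. Then for all $1<p<N$ and all measurable $\Omega$ with $0<|\Omega|<\infty$,
\[
\delta_{p,K}(\Omega)\ge c\,\gamma\,\frac{p(N-p)}N\,\A_K(\Omega)^2.
\]
\end{theorem}

In this section we write
\[
q=p-1,\quad\beta=1-\frac pN,\quad b=\frac\beta q,\quad I(u)=\int_{\R^N}h_K(-\nabla u)^p\,dx,\quad I_0=N^p|K|b^q=N|K|a^{p-1}.
\]
Until the last subsection, $u:\R^N\to[0,1]$ is a continuous, piecewise affine function with compact support, such that $\nabla u\ne0$ a.e. on $\{0<u<1\}$ and $|\{u=1\}|=|K|$.

\subsection{Level sets}
For a compactly supported Lipschitz function $f\ge0$ put
\[
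\mu_f(t)=|\{f>t\}|,\qquad e_f(t)=-\frac d{dt}\int_{\{f>t\}}h_K(-\nabla f)^p\,dx.
\]
Apply the coarea formula and H\"older's inequality on $\{t<f\le t'\}$, and let $t'\downarrow t$. This gives
\begin{equation}\label{e:talenti}
P_K(\{f>t\})^p\le e_f(t)\,|\mu_f'(t)|^q\qquad\text{for a.e. }t>0.
\end{equation}
The function $\mu=\mu_u$ is Lipschitz on $(0,1)$. Since $e_u/|\mu'|$ is bounded and $\mu\ge|K|$, \eqref{e:talenti} and \eqref{e:wulff} show that $|\mu'|$ is bounded away from zero. So
\[
\tau=\log\frac{\mu(t)}{|K|}
\]
is a decreasing bi-Lipschitz change of variable from $(0,1)$ onto an interval $(0,\tau_1)$. We write $E_\tau=\{u>t\}$.

Given $z\in\R^N$, let $v:\R^N\to[0,1]$ be the rearrangement of $u$ centered at $z$, that is, $\{v>t\}=\{\|x-z\|_K<e^{\tau/N}\}$. It is Lipschitz, and
\[
e_v=\bigl(N|K|^{\frac1N}\mu^{1-\frac1N}\bigr)^p\,|\mu'|^{-q}=N^p|K|\,e^{\beta\tau}|\tau'|^{-q}.
\]
We regard $m=e_u/e_v$ as a function of $\tau$; it does not depend on $z$. By \eqref{e:talenti} and \eqref{e:wulff},
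\begin{equation}\label{e:m}
m(\tau)\ge\left(1+\gamma\,\A_K(E_\tau)^2\right)^p\qquad\text{for a.e. }\tau\in(0,\tau_1).
\end{equation}
Set $\ell=\frac1q\log m\ge0$ on $(0,\tau_1)$ and $\ell=+\infty$ on $[\tau_1,\infty)$, and let $k=\min\{\ell,1\}$.

\begin{lemma}\label{l:ode}
For every $z$, the function $y(\tau)=|\{u>t\}\setminus\{v>t\}|/\mu(t)$ is $2$-Lipschitz on $(0,\tau_1)$, and for a.e. $\tau$ in this interval
\[
\left|\frac{dy}{d\tau}\right|\le C\left(\sqrt{\frac kp}+k+\frac yq\right).
\]
\end{lemma}

\begin{proof}
Let $f_+=\max\{u,v\}$ and $f_-=\min\{u,v\}$. Then $\mu_{f_\pm}=\mu\pm y\mu$. Both functions are nonincreasing in $t$, so $y\mu$ is Lipschitz and $\xi:=(y\mu)'/\mu'\in[-1,1]$. We have $dy/d\tau=\xi-y$, which proves the first claim.

Next, $e_u+e_v=e_{f_+}+e_{f_-}$. We apply \eqref{e:talenti} and \eqref{e:wulff} to $f_\pm$, drop the asymmetry, and divide by $e_v$:
\[
m+1\ge\sum_\pm\frac{(1\pm y)^{p(1-\frac1N)}}{(1\pm\xi)^q}.
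\]
Here a term with zero numerator is read as zero. By convexity, $(1\pm y)^{-1/N}\ge1\mp y/N$. Hence
\[
(1\pm y)^{1-\frac1N}\ge\left(1-\frac{y^2}N\right)(1\pm\zeta),\qquad\text{where}\quad\zeta=\frac{(N-1)y}{N-y^2},\quad0\le y-\zeta\le\frac yN.
\]
Since $m\ge\frac{m+1}2$ and $-p\log(1-y^2/N)\le2y^2$, we obtain
\[
\Lambda:=\frac1q\log\left(\frac12\sum_\pm\frac{(1\pm\zeta)^p}{(1\pm\xi)^q}\right)\le\ell+\frac{2y^2}q.
\]
Lemma \ref{l:renyi} gives $|\xi-\zeta|\le C(\sqrt{\Lambda/p}+\Lambda)$. As $y\le1$ and $q<p<N$, it follows that
\[
|\xi-y|\le C\left(\sqrt{\frac\ell p}+\ell+\frac yq\right).
\]
This is the claim where $\ell\le1$. Where $\ell>1$ we have $|\xi-y|\le2=2k$.
\end{proof}

\subsection{Inequality for piecewise affine functions}

\begin{prop}\label{p:affine}
We have $I(u)\ge I_0\left(1+c\,\gamma p\beta\,\A_K(\{u=1\})^2\right)$.
\end{prop}

\begin{proof}
Write $I(u)=I_0(1+\beta\varepsilon)$. Since $I(u)=\int_0^1m\,e_v\,dt$, H\"older's inequality gives
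\[
1=\left(\int_0^1dt\right)^p\le\frac{I(u)}{N^p|K|}\left(\int_0^1m^{-1/q}e^{-b\tau}|\tau'|\,dt\right)^q.
\]
Therefore
\begin{equation}\label{e:holder}
e^{-b\varepsilon}\le(1+\beta\varepsilon)^{-1/q}\le\int_0^\infty e^{-\ell}\,be^{-b\tau}\,d\tau.
\end{equation}
In particular $\varepsilon\ge0$ and $\int_0^\infty(1-e^{-\ell})e^{-b\tau}d\tau\le\varepsilon$. As $k\le2(1-e^{-\ell})$ and $bq<1$,
\begin{equation}\label{e:k}
\int_0^qk\,d\tau\le6\varepsilon.
\end{equation}
We have to show that $\A_K(\{u=1\})^2\le C\varepsilon/(p\gamma)$. Since $p\gamma\le1$, we may assume $\varepsilon\le\frac1{24}$.

\medskip\noindent
\textbf{Step 1: choice of a level.} We look for $\tau_*\in(0,\tau_1)$ at which \eqref{e:m} holds and $q\,\ell(\tau_*)\le20\varepsilon$.

If $q>6\varepsilon$, then by \eqref{e:k} we have $k\le6\varepsilon/q<1$ on a subset of $(0,q)$ of positive measure. So we can take $\tau_*<q$.

If $q\le6\varepsilon$, then $q\le\frac14$, so $\beta\ge\frac38$ and $b\varepsilon\ge\frac1{16}$. In this case we can take $\tau_*<20\varepsilon$. Indeed, otherwise $\ell\ge20\varepsilon/q\ge20b\varepsilon$ a.e. on $(0,20\varepsilon)$. The right-hand side of \eqref{e:holder} would then be at most $2e^{-20b\varepsilon}<e^{-b\varepsilon}$.

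In both cases \eqref{e:m}, together with $\log(1+x)\ge x/2$ on $[0,2]$, gives
\[
\A_K(E_{\tau_*})^2\le\frac{40\,\varepsilon}{p\gamma}.
\]

\medskip\noindent
\textbf{Step 2: back to the top level.} Let $z$ be an optimal center for $\A_K(E_{\tau_*})$. Then $2y(\tau_*)=\A_K(E_{\tau_*})$ and $2y(0^+)\ge\A_K(\{u=1\})$. In the second case $y(0^+)\le y(\tau_*)+40\varepsilon$, because $y$ is $2$-Lipschitz. In the first case $\tau_*<q$, so Lemma \ref{l:ode}, Gronwall's inequality and \eqref{e:k} give
\[
y(0^+)\le C\left(y(\tau_*)+\int_0^q\Bigl(\sqrt{k/p}+k\Bigr)d\tau\right)\le C\left(y(\tau_*)+\sqrt{\frac{6\varepsilon q}p}+6\varepsilon\right).
\]
Either way $y(0^+)\le C(y(\tau_*)+\sqrt\varepsilon)\le C\sqrt{\varepsilon/(p\gamma)}$.
\end{proof}

\subsection{General sets}

\begin{proof}[Proof of Theorem \ref{t:transfer}]
By scaling let $|\Omega|=|K|$. Put $\kappa=c\gamma p\beta$, with $c\le1$ from Proposition \ref{p:affine}, so that $\kappa\le\beta$. Let $w\in D^{1,p}(\R^N)$ satisfy $w\ge1$ a.e. on $\Omega$. Take compactly supported piecewise affine functions $w_j\to w$ in $D^{1,p}$. Perturbing their values at the vertices, we may assume that $\nabla w_j\ne0$ a.e. on $\{w_j\ne0\}$.

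Fix $\vartheta>1$, and let $u_j=\min\{\vartheta(w_j)_+,1\}$ and $\Omega_j=\{u_j=1\}$. By the Sobolev inequality, $|\Omega\setminus\Omega_j|\to0$ and $|\Omega_j|$ is bounded. Along a subsequence, $|\Omega_j|\to(1+s)|K|$ with $s\ge0$, and $\A_K(\Omega_j)\to A$. Using an optimal center of $\Omega_j$ for $\Omega$, we get
\[
\A_K(\Omega)\le2s+(1+s)A\le A+4s.
\]
Since also $\A_K(\Omega)\le2$, we have $\A_K(\Omega)^2\le2A^2+32\min\{s,1\}$. Proposition \ref{p:affine}, applied to a rescaling of $u_j$, gives in the limit
\[
\vartheta^p\,\frac{I(w)}{I_0}\ge(1+s)^\beta(1+\kappa A^2)\ge1+\frac\beta2\min\{s,1\}+\kappa A^2\ge1+\frac\kappa{64}\,\A_K(\Omega)^2.
\]
Let $\vartheta\downarrow1$ and take the infimum over $w$.
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:mainK}}\label{s:proof}

We may assume that $c\le1$ in Theorem \ref{t:per}. Theorem \ref{t:transfer} with $K=B_1$ and $\gamma=c/N$ gives the inequality in Theorem \ref{t:main}. With an arbitrary $K$ and $\gamma=c/N^3$ it gives the inequality in Theorem \ref{t:mainK}. The last assertion of each theorem follows from Proposition \ref{p:upper} by scaling.\qed

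\appendix
\section{}

The following lower bound for a R\'enyi divergence was used in Lemma \ref{l:ode}.

\begin{lemma}\label{l:renyi}
Let $p>1$, $\xi,\zeta\in[-1,1]$ and $d=|\xi-\zeta|/2$. Then
\[
\frac1{p-1}\log\left(\frac12\sum_\pm\frac{(1\pm\zeta)^p}{(1\pm\xi)^{p-1}}\right)\ge\frac14\min\{pd^2,d\},
\]
where a term with zero numerator is read as zero.
\end{lemma}

\begin{proof}
If $d=0$ both sides vanish. If $d>0$ and $|\xi|=1$, the left-hand side is infinite. In the remaining case put $P_\pm=\frac{1\pm\zeta}2$, $Q_\pm=\frac{1\pm\xi}2$ and $x_\pm=P_\pm/Q_\pm$. For $s>1$ let
\[
S_s=\sum_\pm P_\pm x_\pm^{s-1}=1+\sum_\pm Q_\pm\bigl(x_\pm^s-1-s(x_\pm-1)\bigr).
\]
By Jensen's inequality, $\frac1{s-1}\log S_s$ is nondecreasing in $s$.

The expression $x^s-1-s(x-1)$ is nonnegative for $x\ge0$. By Taylor's formula it is at least $\frac{s(s-1)}2(x-1)^2$ when $x\ge1$ and $s\ge2$, and also when $x\le1$ and $s\le2$. One of $x_\pm$ is larger than $1$ and the other is smaller, and $Q_\pm(x_\pm-1)^2\ge d^2$. Hence $S_s\ge1+\frac{s(s-1)}2d^2$.

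Choose $s=\min\{p,1+1/d\}$. Then $\frac{s(s-1)}2d^2\le1$, and so
\[
\frac{\log S_p}{p-1}\ge\frac{\log S_s}{s-1}\ge\frac{sd^2}4\ge\frac14\min\{pd^2,d\}.\qedhere
\]
\end{proof}

\end{document}
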